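# The de Figueiredo–Lions–Nussbaum conjecture on a priori bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Figueiredo, Lions and Nussbaum proved a priori bounds for positive solutions of the Dirichlet problem for $-\Delta u=f(u)$, with $f$ superlinear and subcritical, when the domain is convex or $f(s)/s^{(N+2)/(N-2)}$ is nonincreasing. They needed an additional hypothesis on $f$ and conjectured that it is superfluous. We settle both cases for all $N\ge3$. Under the monotonicity assumption, the conjecture is true for $N\ge4$ and false for $N=3$. Without that assumption, it is false in every bounded smooth domain, even for convex $f$ comparable to $s^q$, for any $q$ strictly between $N/(N-2)$ and $(N+2)/(N-2)$.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge3$, be a bounded smooth domain with first Dirichlet eigenvalue $\lambda_1$. Let $f$ be locally Lipschitz on $[0,\infty)$, and put
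$$p=\frac{N+2}{N-2},\qquad F(s)=\int_0^sf,\qquad P(s)=2NF(s)-(N-2)sf(s).$$
We consider solutions $u\in C^2(\overline\Omega)$ of
$$-\Delta u=f(u),\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
We say that (1.1) *has an a priori bound* if its set of solutions is bounded in $L^\infty(\Omega)$. The relevant hypotheses are
$$\liminf_{s\to\infty}\frac{f(s)}s>\lambda_1,\qquad \lim_{s\to\infty}\frac{f(s)}{s^p}=0, \tag{S}$$
$$f(s)/s^p\ \text{ is nonincreasing on }(0,\infty), \tag{M}$$
$$\limsup_{s\to\infty}\frac{sf(s)-\theta F(s)}{s^2f(s)^{2/N}}\le0\quad\text{for some }\theta\in[0,p+1). \tag{T}$$

### Previous results

De Figueiredo, Lions and Nussbaum [9] proved in 1982 that (S) and (T) imply an a priori bound if $\Omega$ is convex or (M) holds. They conjectured that (T) can be removed; see [6, 17] for the history. Condition (T) is automatic when $f(s)=o(s^{N/(N-2)})$.

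Gidas and Spruck [12] obtained the bound when $f(s)/s^q$ has a finite positive limit for some $1<q<p$. Their rescaling method has been extended to regularly varying nonlinearities of index less than $p$ [11, 18, 20].

Close to critical growth, the best results we know are those of Castro and Pardo [6, 7]. They cover
$$f_\alpha(s)=\frac{s^p}{[\ln(e+s)]^\alpha}\qquad\text{for }\alpha>\frac2{N-2}.$$
Clapp, Pardo, Pistoia and Saldaña [8] note that the bound is unknown for small $\alpha$. They construct solutions for $f_\alpha$ that blow up as $\alpha\to0$, and further such families appear in [1, 10]. The nonlinearity varies along these families, so they do not decide the conjecture.

The preprint [5, Theorem 1.1] asserts the bound under (S) and (M) in all dimensions $N\ge3$. Its proof estimates $\int|w(x+y)-w(x)|\,dy$ by a multiple of $\|\nabla w\|_{L^1}$ (the term $I_3$ there), which fails for concentrating functions. The published version [6] has additional hypotheses. Theorems 1 and 2 below show that the assertion is true precisely when $N\ge4$.

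### New results

**Theorem 1.** *Assume (S) and (M).*

*(a) If $N\ge4$, then (1.1) has an a priori bound.*

*(b) If $N=3$ and $\liminf_{s\to\infty}P(s)/s^4>0$, then (1.1) has an a priori bound.*

*In particular, the bound holds for $f_\alpha$ for every $\alpha>0$, every $N\ge3$ and every $\Omega$.*

In dimension three some extra hypothesis is necessary, and the exponent $4$ in (b) is optimal.

**Theorem 2.** *Let $N=3$, $\alpha>0$, $0<\gamma<1$, $T_j=\exp(10^j)$, and*
$$f(s)=s^5\Big[\sum_{j\ge1}10^{-\alpha j}e^{-s/T_j}+(1+s)^{-2-\gamma}\Big].$$
*Then $f$ satisfies (S) and (M), $cf_\alpha\le f\le Cf_\alpha$, and $P(s)\ge cs^{4-\gamma}$ for $s\ge1$, with constants $c,C>0$. Nevertheless, in every $\Omega$, problem (1.1) has solutions $u_n$ with $\|u_n\|_\infty\to\infty$.*

Without (M), the conjecture fails in all dimensions $N\ge3$, even in a ball.

**Theorem 3.** *Let $\frac N{N-2}<q<p$. There is an increasing, strictly convex $f\in C^1([0,\infty))\cap C^\infty((0,\infty))$ with*
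$$cs^q\le f(s)\le Cs^q\qquad(s\ge0),$$
*where $c,C>0$, such that in every $\Omega$ problem (1.1) has solutions $u_n$ with $\|u_n\|_\infty\to\infty$.*

Together with [9], this shows that $N/(N-2)$ is the threshold exponent up to which superlinearity and a growth bound give an a priori bound in convex domains. Entire positive solutions for certain nonlinearities comparable to $s^q$ were known [18, Section 3]. In that example $f(s)/s^q$ is constant for large $s$, so the Dirichlet problem does have an a priori bound.

**Theorem 4.** *There is $A_N>0$ such that, for all $A>A_N$ and $\alpha>0$, problem (1.1) with*
$$f(s)=\frac{s^p}{\big[\ln(e+s)+A+A\sin\ln(e+s)\big]^\alpha}$$
*has an unbounded sequence of solutions in every $\Omega$.*

Here $f/f_\alpha\to1$ at infinity. By Theorem 1, the validity of the a priori bound is therefore not preserved under asymptotic equivalence of nonlinearities.

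### Method

The counterexamples develop the key idea of [8]. At the height of a bubble, a slowly varying factor multiplying $s^p$ is almost constant. Only its variation across the bubble enters the Lyapunov–Schmidt equation for the scale, where it competes with the Robin function.

We keep $f$ fixed and use the height of the bubble as the asymptotic parameter. We then design $f$ so that the reduced problem is solvable at infinitely many heights. In Theorems 3 and 4 the perturbation of $s^p$ is much larger than the Robin term. We therefore carry out the reduction both in $\mathbb R^N$ and in the domain, and compare the two energies.

Theorem 1 shows that under (M) this balance cannot occur when $N\ge4$. Its proof combines the Pohozaev approach of [9] with moving spheres, as developed by Li–Zhang [15] and Li–Li [14].

## 2. A criterion for concentration

The bubbles
$$U_\mu(y)=[N(N-2)]^{\frac{N-2}4}\Big(\frac{\mu}{\mu^2+|y|^2}\Big)^{\frac{N-2}2}$$
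solve $-\Delta U_\mu=U_\mu^p$. We use their nondegeneracy [3, 19]: every solution $\phi\in D^{1,2}(\mathbb R^N)$ of $-\Delta\phi=pU_\mu^{p-1}\phi$ is a linear combination of $\partial_\mu U_\mu$ and the $\partial_{y_j}U_\mu$.

Let $H(x,x')$ be the fundamental solution of $-\Delta$ minus the Green function of $\Omega$, the latter extended by zero outside $\Omega\times\Omega$. The Robin function $\varrho(x)=H(x,x)$ is positive and continuous in $\Omega$, and tends to $+\infty$ at $\partial\Omega$. Put
$$\varrho_*=\min_\Omega\varrho,\qquad b_N=\tfrac12\Big(\int U_1^p\Big)^2.$$
In Sections 2 and 3, unmarked integrals are over $\mathbb R^N$.

Fix $r\in(\frac N{N-2},p)$ and a compact interval $I\subset(0,\infty)$. Let $S=1+\max_{\mu\in I}U_\mu(0)$. For $h\in C^1([0,\infty))$ with $h(0)=0$, define
$$[h]=\sup_{0<s\le S}s^{1-r}|h'(s)|,\qquad \hat h(s)=\int_0^sh.$$
Since $U_\mu^{r+1}$ is integrable,
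$$\Big|\int\hat h(U_\mu)\Big|\le C[h]\qquad(\mu\in I). \tag{2.1}$$
For $\varepsilon>0$, set
$$\Psi(\mu)=b_N\varrho_*(\varepsilon\mu)^{N-2}-\int\hat h(U_\mu).$$

**Proposition 5.** *There are $\eta_0,C_0,c_0>0$, depending only on $N,r,I$, with the following property. For every $\Omega$ and $\vartheta>0$ there is $\varepsilon_0>0$ such that, whenever $0<\varepsilon<\varepsilon_0$, $[h]\le\eta_0$ and*
$$\min_{\partial I}\Psi-\min_I\Psi\ \ge\ C_0[h]^2+\vartheta\varepsilon^{N-2}, \tag{2.2}$$
*the Dirichlet problem for $-\Delta v=v^p+h(v)$ in $\Omega/\varepsilon$ has a positive classical solution with $\max v\ge c_0$.*

**Proof.** Let $D=\Omega/\varepsilon$, and let $K=\{\varrho\le\varrho_*+1\}$, a compact subset of $\Omega$. Put $g(s)=s^p+h(s)$ for $s\ge0$ and $g(s)=0$ for $s<0$. Then $g\in C^1(\mathbb R)$.

For $\mu\in I$ and $\xi\in K$, write
$$z=\xi/\varepsilon,\qquad a=(\mu,z),\qquad U=U_\mu(\cdot-z),\qquad Z_j=U^{p-1}\partial_{a_j}U\quad(0\le j\le N).$$
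Constants $C$ depend only on $N,r,I$, and constants $C_\Omega$ may also depend on $\Omega$. The symbol $o(1)$ refers to $\varepsilon\to0$ with $\Omega$ fixed, and is uniform in $h,\mu,\xi$.

**Step 0: potentials.** Put $\sigma=(N-2)r-N\in(0,2)$, so that $(N-2)(r-1)=2+\sigma$. Write $\langle y\rangle=1+|y-z|$. Let $Y_b$ be the Banach space of continuous functions on $\mathbb R^N$ with finite norm
$$\|k\|_b=\sup\langle y\rangle^b|k(y)|.$$
The functions $U^p$ and $Z_j$, and their derivatives in $a$, are bounded in $Y_{N+2}$. The Newtonian potential $G_0$ satisfies the standard estimates
$$\|G_0k\|_{b-2}\le C_b\|k\|_b\quad(2<b<N),\qquad \|G_0k\|_{N-2}\le C_b\|k\|_b\quad(b>N). \tag{2.3}$$
In particular, $G_0:Y_{2+\sigma}\to L^\infty$ is bounded.

Let $Gk$ be the solution of $-\Delta v=k$ in $D$ with zero boundary values, extended by zero. Put $\mathcal R=G_0-G$. Both $|Gk|$ and $|\mathcal Rk|$ are at most $G_0|k|$. The function $\mathcal Rk$ is harmonic in $D$. It equals $G_0k$ outside $D$, where $\langle y\rangle\ge\operatorname{dist}(K,\partial\Omega)/\varepsilon$. The maximum principle gives
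$$|\mathcal Rk|\le C_\Omega\min\{\varepsilon^{N-2},\langle y\rangle^{2-N}\}\,\|k\|_{N+\sigma}. \tag{2.4}$$
Since $U^{p-1}\le C\langle y\rangle^{-4}$ and $\sigma<2$, it follows that
$$\|U^{p-1}\mathcal Rk\|_{N+\sigma}+\Big|\int Z\,\mathcal Rk\Big|\le o(1)\|k\|_{N+\sigma}. \tag{2.5}$$

**Step 1: the linear operator.** We claim that
$$\mathcal L(\kappa,c)=\Big(\kappa-pU^{p-1}G_0\kappa-c\cdot Z,\ \int Z\,G_0\kappa\Big)$$
is an isomorphism of $Y_b\times\mathbb R^{N+1}$, with $\|\mathcal L^{-1}\|\le C$, for both $b=2+\sigma$ and $b=N+\sigma$.

The operator $U^{p-1}G_0$ maps $Y_{2+\sigma}$ boundedly into $Y_4$, and $Y_{N+\sigma}$ boundedly into $Y_{N+2}$. This gain in decay, local elliptic estimates and the Arzelà–Ascoli theorem show that it is compact on both spaces. Hence $\mathcal L$ is a compact perturbation of the identity.

Suppose $\mathcal L(\kappa,c)=0$. Iterating (2.3) gives $\kappa\in Y_{N+2}$. Thus $\phi=G_0\kappa\in D^{1,2}$, and
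$$-\Delta\phi-pU^{p-1}\phi=c\cdot Z.$$
The Gram matrix $(\int Z_j\partial_{a_i}U)$ is positive definite, so testing with $\partial_{a_i}U$ gives $c=0$. Nondegeneracy and $\int Z\phi=0$ then give $\phi=0$. So $\mathcal L$ is invertible. The bound on its inverse is uniform by translation invariance and continuity in $\mu\in I$.

**Step 2: the projected problem.** We seek $k=U^p+\kappa$ and $c\in\mathbb R^{N+1}$ such that $v=Gk$ satisfies
$$k=g(v)+c\cdot Z\ \text{ in }\mathbb R^N,\qquad \int Z(v-U)=0. \tag{2.6}$$
Since $v=U+G_0\kappa-\mathcal Rk$, this is equivalent to $\mathcal L(\kappa,c)=\mathcal N(\kappa)$, where
$$\mathcal N(\kappa)=\Big(g(v)-U^p-pU^{p-1}G_0\kappa,\ \int Z\,\mathcal Rk\Big).$$

Choose $C_1$ such that $\|G_0|k|\|_{N-2}\le C_1$ whenever $\|\kappa\|_{N+\sigma}\le1$. For $0<\tau\le1$, consider the convex set
$$\mathcal V=\{w:\ \|w\|_{N-2}\le C_1,\ \|w-U\|_\infty\le\tau\}.$$
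Given $\delta>0$, we can choose $\tau$ and $\eta_0$ so small that
$$\|g'(w)-pU^{p-1}\|_{2+\sigma}\le\delta\qquad\text{for all }w\in\mathcal V. \tag{2.7}$$
Indeed, $w\le S$, so $h'$ contributes at most $C[h]$. The function $w_+^{p-1}-U^{p-1}$ is $O(\langle y\rangle^{-4})$ and tends uniformly to zero with $\tau$.

If $\|\kappa\|_{N+\sigma}\le\tau'\le1$, then $\|v-U\|_\infty\le C\tau'+o(1)$. Thus $v\in\mathcal V$ when $\tau'$ and $\varepsilon$ are small. For $\kappa,\tilde\kappa$ in this ball, the first component of $\mathcal N(\kappa)-\mathcal N(\tilde\kappa)$ is
$$(V-pU^{p-1})\,G(\kappa-\tilde\kappa)-pU^{p-1}\mathcal R(\kappa-\tilde\kappa),$$
where $V$ is an average of $g'(w)$ along a segment in $\mathcal V$. By (2.5) and (2.7), $\mathcal N$ has Lipschitz constant at most $C\delta+o(1)$ in the $Y_{N+\sigma}$ norm. Also $\|\mathcal N(0)\|\le C[h]+o(1)$, because
$$0\le U^p-(GU^p)^p\le pU^{p-1}\mathcal RU^p.$$

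Choose $\delta,\tau,\tau',\eta_0$ small, in this order, depending only on $N,r,I$. Then take $\varepsilon$ small. The contraction principle gives a unique solution of (2.6) with $\|\kappa\|_{N+\sigma}\le\tau'$, and it satisfies
$$\|\kappa\|_{N+\sigma}\le C[h]+o(1)\le\tau'/2.$$

For fixed $\varepsilon$, system (2.6) is of class $C^1$ in $(k,c,a)$, since $D$ is bounded and $g\in C^1$. Its derivative in $(k,c)$ is invertible by the contraction estimate. Norms centred at nearby points are equivalent with constants close to $1$. The implicit function theorem and uniqueness therefore show that $a\mapsto v\in C^1(\overline D)$ is of class $C^1$.

The same contraction argument applies with $G$ replaced by $G_0$ and $\mathcal R$ by $0$. It gives a solution $(k^0,c^0)$ of the whole-space version of (2.6), with
$$W=G_0k^0\in\mathcal V,\qquad \|k^0-U^p\|_{N+\sigma}\le C[h]. \tag{2.8}$$
By uniqueness, $k^0$ depends on $z$ only by translation.

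**Step 3: comparison of $v$ and $W$.** Put
$$\psi=v-W=G_0(k-k^0)-\mathcal Rk,\qquad V=\int_0^1g'(W+t\psi)\,dt.$$
Subtracting the two systems gives $\int Z\psi=0$ and
$$\mathcal L(k-k^0,c-c^0)=\Big((V-pU^{p-1})\psi-pU^{p-1}\mathcal Rk,\ \int Z\,\mathcal Rk\Big).$$
Step 1 with $b=2+\sigma$, together with (2.3), (2.4) and (2.7), yields
$$\|k-k^0\|_{2+\sigma}\le C\delta\|\psi\|_\infty+C_\Omega\varepsilon^{N-2},\qquad \|\psi\|_\infty\le C\|k-k^0\|_{2+\sigma}+C_\Omega\varepsilon^{N-2}.$$
For small $\delta$, both left sides are therefore at most $C_\Omega\varepsilon^{N-2}$. We also know that $\|k-k^0\|_{N+\sigma}+\|\psi\|_{N-2}\le C$. Hence
$$\int|k-k^0|+\int\langle y\rangle^{-2-\sigma}|\psi|\le C_\Omega\int\langle y\rangle^{-2-\sigma}\min\{\varepsilon^{N-2},\langle y\rangle^{2-N}\}=o(1). \tag{2.9}$$

**Step 4: the energy.** Let $\hat g(s)=\int_0^sg$, and define
$$J(w)=\tfrac12\int|\nabla w|^2-\int\hat g(w),\qquad \Phi(\mu,\xi)=J(v).$$
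By the symmetry of $G$,
$$\int|\nabla v|^2-\int|\nabla W|^2=\int kv-\int k^0W=\int(k+k^0)\psi+\int k\,\mathcal Rk^0.$$
Using (2.6) and $\int Z\psi=0$, we obtain
$$J(v)-J(W)=\frac12\int k\,\mathcal Rk^0+\int\Big[\frac{g(v)+g(W)}2\,\psi-\hat g(v)+\hat g(W)\Big].$$
By (2.7), the bracket has absolute value at most $C\langle y\rangle^{-2-\sigma}\psi^2$. Its integral is $o(\varepsilon^{N-2})$ by Step 3. By (2.4) and (2.9), replacing $k$ by $k^0$ in the first integral also costs $o(\varepsilon^{N-2})$.

Next,
$$\varepsilon^{2-N}\int k^0\,\mathcal Rk^0=\iint H(\varepsilon y,\varepsilon y')\,k^0(y)k^0(y')\,dy'\,dy.$$
Fix $T>1$ and split this integral into three regions.

- The region $|y-z|>T$ contributes at most $C_\Omega T^{-\sigma}$, by (2.4).
- For small $\varepsilon$, so does the region $|y-z|\le T<|y'-z|$, since there $0\le H\le C_\Omega$ by the maximum principle.
- On the remaining region, $H(\varepsilon y,\varepsilon y')=\varrho(\xi)+o(1)$.

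Letting $\varepsilon\to0$ and then $T\to\infty$, we conclude that
$$\Phi(\mu,\xi)=J(W)+\tfrac12\varepsilon^{N-2}\Big[\Big(\int k^0\Big)^2\varrho(\xi)+o(1)\Big]. \tag{2.10}$$
Here $J(W)$ and $\int k^0$ are independent of $\xi$.

By (2.8),
$$\int k^0=\mu^{\frac{N-2}2}\int U_1^p+O([h]),\qquad \|W-U\|_{N-2}\le C[h],\qquad \int|\nabla(W-U)|^2\le C[h]^2.$$
In particular, $\int k^0$ is bounded away from zero when $\eta_0$ is small. For $h=0$, the functional $J$ is $C^2$ on $D^{1,2}$, and $U$ is a critical point whose critical value $E_0$ is independent of $a$. Moreover, $\int|\hat h(W_+)-\hat h(U)|\le C[h]^2$. Thus
$$J(W)=E_0-\int\hat h(U_\mu)+O([h]^2).$$
Since $C_\Omega[h]\varepsilon^{N-2}\le[h]^2+o(\varepsilon^{N-2})$, we obtain, with $C_2=C_2(N,r,I)$,
$$\Big|\Phi(\mu,\xi)-E_0-b_N\varrho(\xi)(\varepsilon\mu)^{N-2}+\int\hat h(U_\mu)\Big|\le C_2[h]^2+o(\varepsilon^{N-2}). \tag{2.11}$$

**Step 5: conclusion.** Let $(\mu,\xi)$ minimize $\Phi$ on $I\times K$. By (2.10), $\varrho(\xi)=\varrho_*+o(1)$, so $\xi$ is interior to $K$. By (2.11),
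$$\Psi(\mu)\le\min_I\Psi+2C_2[h]^2+o(\varepsilon^{N-2}).$$
Take $C_0=2C_2$. For small $\varepsilon$, (2.2) then shows that $\mu$ is interior to $I$. Consequently,
$$0=\partial_{a_i}J(v)=\sum_jc_j\int Z_j\,\partial_{a_i}v\qquad(0\le i\le N).$$
Differentiating the constraint in (2.6) gives
$$\int Z_j\,\partial_{a_i}v=\int Z_j\,\partial_{a_i}U-\int(\partial_{a_i}Z_j)(v-U)=\int Z_j\,\partial_{a_i}U+O(\tau).$$
For small $\tau$ this matrix is invertible, so $c=0$.

Thus $-\Delta v=g(v)$ in $D$, and $v$ is classical by elliptic regularity. Since $g=0$ on $(-\infty,0]$, we have $v\ge0$. Finally, for small $\tau$,
$$v(z)\ge U_\mu(0)-\tau\ge c_0:=\tfrac12\min_{\mu'\in I}U_{\mu'}(0).$$
The strong maximum principle gives $v>0$ in $D$. ∎

## 3. The counterexamples

Given $f$ and numbers $M_n,L_n>0$, put
$$\varepsilon_n=(L_nM_n^{p-1})^{-1/2},\qquad h_n(s)=\frac{f(M_ns)}{L_nM_n^p}-s^p. \tag{3.1}$$
If Proposition 5 applies to $(\varepsilon_n,h_n)$ and gives $v_n$, then $u_n(x)=M_nv_n(x/\varepsilon_n)$ solves (1.1), and $\max u_n\ge c_0M_n$. In each example we choose $M_n\to\infty$ and $L_n$ with $\varepsilon_n\to0$, and verify the hypotheses for all large $n$. We write $\Psi_n$ for the corresponding function $\Psi$.

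### Proof of Theorem 2

Write $f(s)=s^5L(s)$ and $a_j=10^{-\alpha j}$. The function $L$ is decreasing, so (M) holds.

Let $T_{n-1}\le s\le T_n$ with $n\ge3$. The terms with $j\ge n-1$ have sum between $a_n/e$ and $Ca_n$. The earlier terms have sum at most $C\exp(-s^{9/10})$. Since $a_n$ is comparable to $(\ln s)^{-\alpha}$, we get $cf_\alpha\le f\le Cf_\alpha$, and hence (S). For $s\ge1$,
$$P(s)=6\int_0^s(L(t)-L(s))t^5\,dt\ge6\int_0^s\big[(1+t)^{-2-\gamma}-(1+s)^{-2-\gamma}\big]t^5\,dt\ge cs^{4-\gamma}.$$

Set
$$\beta=1-10^{-\alpha},\qquad L_n=\sum_{j\ge n}a_j=\frac{a_n}\beta,\qquad M_n=\big(T_nL_n^{-1/2}\big)^{1/3},\qquad \tau_n=\frac{T_{n-1}}{M_n}.$$
Then $L_n=T_n^{o(1)}$ and $M_n=T_n^{1/3+o(1)}$. Moreover,
$$\varepsilon_n=\frac{M_n}{T_n}=T_n^{-2/3+o(1)},\qquad \tau_n^3=T_n^{-7/10+o(1)}. \tag{3.2}$$
The function
$$\Psi_\infty(\mu)=b_3\varrho_*\mu+\frac\beta7\,\mu^{-1/2}\int U_1^7$$
has a unique minimum point $\mu_0>0$. Take $I=[\mu_0/2,2\mu_0]$ and $r=7/2$. We split $h_n$ into three parts.

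*Terms with $j\ge n$.* These give
$$h_n^{(1)}(s)=s^5L_n^{-1}\sum_{j\ge n}a_j\big(e^{-M_ns/T_j}-1\big).$$
By Taylor's formula,
$$[h_n^{(1)}+\beta\varepsilon_ns^6]\le C\big(\varepsilon_n^2+M_n/T_{n+1}\big)=o(\varepsilon_n).$$

*Terms with $j<n$.* These give $h_n^{(2)}(s)=s^5L_n^{-1}\sum_{j<n}a_je^{-M_ns/T_j}$. We have
$$|(h_n^{(2)})'(s)|\le CL_n^{-1}s^4e^{-s/(2\tau_n)},\qquad 0\le\hat h_n^{(2)}(s)\le CL_n^{-1}\min\{s,\tau_n\}^6.$$
Use $U_\mu\le C/|y|$, (3.2) and $7/10>2/3$ to obtain
$$[h_n^{(2)}]^2\le CL_n^{-2}\tau_n^3=o(\varepsilon_n),\qquad 0\le\int\hat h_n^{(2)}(U_\mu)\le CL_n^{-1}\tau_n^3=o(\varepsilon_n).$$

*The last term.* This is $h_n^{(3)}(s)=L_n^{-1}s^5(1+M_ns)^{-2-\gamma}$. Since $U_\mu^{4-\gamma}$ is integrable in $\mathbb R^3$,
$$[h_n^{(3)}]^2\le CL_n^{-2}M_n^{-3}=o(\varepsilon_n),\qquad 0\le\int\hat h_n^{(3)}(U_\mu)\le CL_n^{-1}M_n^{-2-\gamma}=o(\varepsilon_n).$$

With (2.1), these estimates give $[h_n]^2=o(\varepsilon_n)$ and $\Psi_n/\varepsilon_n\to\Psi_\infty$ uniformly on $I$. Hence (2.2) holds for large $n$, with
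$$\vartheta=\tfrac12\Big(\min_{\partial I}\Psi_\infty-\Psi_\infty(\mu_0)\Big)>0.\qquad∎$$

### Proof of Theorem 3

Fix $r\in(\frac N{N-2},q)$ and let $\omega(s)=s^{p+1}-s^{p+2}$. There are $d_1,d_2>0$ such that
$$-\int\hat\omega(U_\mu)=-d_1\mu^{-\frac{N-2}2}+d_2\mu^{-(N-2)}.$$
This function has a unique minimum point $\mu_0$. Take $I=[\mu_0/2,2\mu_0]$, and let $d_0>0$ be the difference between its minimum on $\partial I$ and its value at $\mu_0$. This fixes $S,\eta_0,C_0$ independently of $\Omega$.

Choose $g_0$, smooth on $(0,\infty)$ with $g_0''>0$, such that $g_0(s)=s^p$ on $[0,2S]$ and $g_0''(s)=s^{r-2}$ for $s\ge3S$. Let $\chi$ be a smooth cutoff equal to $1$ on $[0,S]$ and to $0$ on $[2S,\infty)$. For small $\eta>0$, the function
$$g_1=g_0+\eta\chi\omega$$
satisfies $g_1(0)=g_1'(0)=0$ and $g_1''>0$ on $(0,\infty)$. For every $i\ge0$,
$$|g_1^{(i)}(s)|\le C_i\min\{s^{p-i},s^{r-i}\}.$$

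For $\Lambda>1$, define
$$f(s)=\sum_{j\in\mathbb Z}\Lambda^{jq}g_1(\Lambda^{-j}s).$$
Since $r<q<p$, this series and its termwise derivatives converge locally uniformly on $(0,\infty)$. Thus $f,f',f''>0$ there, and
$$f(\Lambda s)=\Lambda^qf(s).$$
This identity gives $cs^q\le f(s)\le Cs^q$ and $f'(s)\le Cs^{q-1}$. In particular, $f\in C^1([0,\infty))$.

The terms with $j\ne0$ satisfy
$$|f'(s)-g_1'(s)|\le C\sum_{j\ge1}\big(\Lambda^{-j(p-q)}s^{p-1}+\Lambda^{-j(q-r)}s^{r-1}\big).$$
We may therefore choose $\Lambda=\Lambda(\eta)$ so that $[f-g_1]\le\eta^2$. Then $h(s)=f(s)-s^p$ satisfies $[h-\eta\omega]\le\eta^2$ and $[h]\le C\eta$. By (2.1),
$$\min_{\partial I}\Psi-\min_I\Psi\ge d_0\eta-C\eta^2-C_\Omega\varepsilon^{N-2}.$$
Fix $\eta$, independently of $\Omega$, so small that
$$[h]\le\eta_0,\qquad d_0\eta-C\eta^2-C_0[h]^2\ge d_0\eta/2.$$
Then, in any $\Omega$, condition (2.2) holds with $\vartheta=1$ for all sufficiently small $\varepsilon$.

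Finally, take $M_n=\Lambda^n$ and $L_n=\Lambda^{n(q-p)}$ in (3.1). Then $h_n=h$ and $\varepsilon_n=\Lambda^{-n(q-1)/2}\to0$, so Proposition 5 applies for large $n$. ∎

### Proof of Theorem 4

Write $f=s^pQ^{-\alpha}$, where $Q$ is the bracket in the statement. Then $Q\ge1$ and $|sQ'(s)|\le1+A$. Take
$$M_n=e^{2\pi n},\qquad t_n=Q(M_n)\sim2\pi n,\qquad L_n=t_n^{-\alpha}.$$
Then $\varepsilon_n$ decays exponentially in $n$, and
$$h_n(s)=s^p\Big[\Big(\frac{t_n}{Q(M_ns)}\Big)^\alpha-1\Big].$$
We have $|Q(M_ns)-t_n|\le(1+A)|\ln s|$, and hence $t_n/Q(M_ns)\le1+(1+A)|\ln s|$. These inequalities give
$$t_n\big(|h_n(s)|+s|h_n'(s)|\big)\le Cs^p(1+|\ln s|)^{\alpha+2}\qquad(s>0). \tag{3.3}$$
Thus $[h_n]=O(1/t_n)$ for any admissible $r$ and $I$. For each fixed $s>0$,
$$t_nh_n(s)\to-\alpha s^p(\ln s+A\sin\ln s).$$

Put $x=-\frac{N-2}2\ln\mu$. By (3.3) and dominated convergence, locally uniformly in $\mu$,
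$$t_n\Psi_n(\mu)\to\alpha\int\!\!\int_0^{U_\mu}s^p(\ln s+A\sin\ln s)\,ds\,dy=\alpha\big[e_0+e_1x+A\operatorname{Im}(e_2e^{ix})\big].$$
Here $e_0$ is a real constant, and
$$e_1=\frac1{p+1}\int U_1^{p+1},\qquad e_2=\frac1{p+1+i}\int U_1^{p+1+i}.$$
The formula
$$\int(1+|y|^2)^{-w}\,dy=\pi^{N/2}\,\frac{\Gamma(w-N/2)}{\Gamma(w)},\qquad w=N+\frac{N-2}2\,i,$$
shows that $e_2\ne0$.

For $A>A_N:=e_1/|e_2|$, the limit function has a strict local minimum. Let $I$ be a small interval around it. For large $n$, the left side of (2.2) is at least $c/t_n$. The right side, with $\vartheta=1$, is $O(t_n^{-2})$. Proposition 5 applies. ∎

## 4. Proof of Theorem 1

Assume (S) and (M), and write $L(s)=f(s)/s^p$. Then $f>0$ on $(0,\infty)$, and
$$P(s)=2N\int_0^s(L(t)-L(s))\,t^p\,dt \tag{4.1}$$
is nonnegative and nondecreasing.

Let $u$ solve (1.1), and extend it by zero outside $\Omega$. Put
$$M=\max u=u(x_0),\qquad m=\int_\Omega u,\qquad d(x)=\operatorname{dist}(x,\partial\Omega).$$
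In this section, positive constants $c,C$ depend only on $f$ and $\Omega$. The mass $m$ may be small, and the proof depends on tracking its exact powers.

### Moving spheres

For $z\in\mathbb R^N$ and $\lambda>0$, set
$$y^*=z+\frac{\lambda^2(y-z)}{|y-z|^2},\qquad u_\lambda(y)=\Big(\frac\lambda{|y-z|}\Big)^{N-2}u(y^*).$$
The following lemma is a version of the method of [15], using the small-volume argument of [2].

**Lemma 6.** *Let $O\subset\Omega$ be open, and let*
$$\Sigma_\lambda=\{y\in O:\ |y-z|>\lambda,\ u_\lambda(y)>0\}.$$
*Suppose that $u>u_\lambda$ on $\partial\Sigma_\lambda\setminus\partial B_\lambda(z)$ for every $\lambda\in(0,\lambda_0]$. Then $u\ge u_\lambda$ in $O\setminus\overline B_\lambda(z)$ for all these $\lambda$.*

**Proof.** In $\Sigma_\lambda$ we have $u_\lambda(y)\le u(y^*)$. By (M),
$$-\Delta u_\lambda=u_\lambda^pL(u(y^*))\le f(u_\lambda).$$
Thus $w_\lambda=u-u_\lambda$ satisfies $-\Delta w_\lambda\ge-K|w_\lambda|$ in $\Sigma_\lambda$, where $K$ is a Lipschitz constant of $f$ on $[0,M]$. Also $w_\lambda\ge0$ on $\partial\Sigma_\lambda$.

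Let $E_\lambda=\{y\in O\setminus\overline B_\lambda(z):w_\lambda(y)<0\}$, a subset of $\Sigma_\lambda$. Testing with $w_\lambda^-$ and using Sobolev's inequality gives
$$\int_{\Sigma_\lambda}|\nabla w_\lambda^-|^2\le C_NK|E_\lambda|^{2/N}\int_{\Sigma_\lambda}|\nabla w_\lambda^-|^2.$$
So $E_\lambda$ is empty whenever its measure is below a threshold independent of $\lambda$.

The set $\{\lambda\in(0,\lambda_0]:E_\lambda=\emptyset\}$ is closed in $(0,\lambda_0]$. It is nonempty, because $u_\lambda\to0$ pointwise off $z$ as $\lambda\to0$, and hence $|E_\lambda|\to0$.

It is also open. Suppose $E_{\bar\lambda}=\emptyset$. Each component of $\Sigma_{\bar\lambda}$ has a boundary point off the sphere, namely one farthest from $z$, and $w_{\bar\lambda}>0$ at that point. The strong maximum principle gives $w_{\bar\lambda}>0$ in $\Sigma_{\bar\lambda}$, and therefore in all of $O\setminus\overline B_{\bar\lambda}(z)$. By dominated convergence, $|E_\lambda|\to0$ as $\lambda\to\bar\lambda$. Connectedness of $(0,\lambda_0]$ finishes the proof. ∎

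### Step 1: mass estimates

Testing (1.1) with the first eigenfunction and using (S), as in [4, 9], gives $\int_\Omega f(u)\,d\le C$. Let $-\Delta\zeta=1$ in $\Omega$, with $\zeta=0$ on $\partial\Omega$. Then
$$m=\int_\Omega f(u)\zeta\le C\int_\Omega f(u)\,d\le C. \tag{4.2}$$
For fixed $R>0$, Hopf's lemma shows that the Green function satisfies $G_\Omega(x,y)\ge c_R\,d(y)$ when $d(x)\ge R$. Hence there is $c_1=c_1(R,\Omega)>0$ such that
$$u\ge c_1m\quad\text{on }\{x\in\Omega:d(x)\ge R\}. \tag{4.3}$$

### Step 2: the boundary and the Pohozaev identity

Choose $\rho>0$ so small that $d$ is smooth on $\{x\in\overline\Omega:d(x)\le2\rho\}$ and the following holds at every boundary point. In coordinates centred at that point, with inner normal $e_N$, the domain is given in $B_{200\rho}$ by $x_N>\varphi(x')$, where $\varphi(0)=0$ and $|\nabla\varphi|\le1/20$.

Let $z\in B_\rho(-3\rho e_N)$ and $\lambda\le10\rho$. If $y\in\overline\Omega\cap B_\lambda(z)$, then $|y|<14\rho$, so $y_N>-\rho$ and
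$$(y-z)_N>\rho>|y-z|/10.$$
It follows that $|y^*-z|<100\rho$, and that $x_N-\varphi(x')$ strictly increases along the segment from $y$ to $y^*$. Hence $y^*\in\Omega$.

With $O=\Omega$, the set $\Sigma_\lambda$ is therefore the inversion of $\Omega\cap B_\lambda(z)$. On its boundary off the sphere, $u>0=u_\lambda$. So Lemma 6 applies with $\lambda_0=10\rho$.

For $x=te_N$ with $0<t\le\rho$, take $\lambda=\sqrt2\,|x-z|<10\rho$. Then $x^*=2x-z$, and the lemma gives
$$u(x)\le2^{\frac{N-2}2}u(2x-z).$$
Averaging over $z\in B_\rho(-3\rho e_N)$ yields
$$u\le Cm\quad\text{on }\{x\in\Omega:d(x)\le\rho\}. \tag{4.4}$$

In this strip we also have $f(u)\le Cm$. If $f(0)=0$, this follows from (4.2), (4.4) and the local Lipschitz bound. If $f(0)>0$, then $\inf f>0$, so $m\ge c$ by the identity in (4.2), and $f(u)\le C\le C'm$.

Let $-\Delta\zeta_1=1$ in the strip, with $\zeta_1=0$ on $\partial\Omega$ and $\zeta_1=1$ on $\{d=\rho\}$. By comparison, $0\le u\le Cm\zeta_1$ there. Thus $|\nabla u|\le Cm$ on $\partial\Omega$, and the Pohozaev identity gives
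$$\int_\Omega P(u)=\int_{\partial\Omega}(x\cdot\nu)|\nabla u|^2\le Cm^2. \tag{4.5}$$

### Step 3: a lower bound around the maximum point

If $d(x_0)\le\rho$, then $M\le C$ by (4.2) and (4.4). Assume from now on that $d(x_0)>\rho$, and put $R=\rho/4$. By (4.3), $u\ge c_1m$ on $\overline B_{3R}(x_0)$. Define
$$\ell=R\Big(\frac{c_1m}{2M}\Big)^{\frac1{N-2}}<R.$$

Let $|z-x_0|\le2R$ and $\lambda\le\ell$. On $\partial B_R(z)$ we have $u_\lambda\le c_1m/2<u$. Lemma 6 therefore applies with $O=B_R(z)$ and $\lambda_0=\ell$. The function $u-u_\ell$ vanishes on $\partial B_\ell(z)$, so its outward derivative there is nonnegative:
$$2\,\partial_eu(z+\ell e)+\frac{N-2}\ell\,u(z+\ell e)\ge0\qquad(|e|=1).$$
For $y\in\overline B_\ell(x_0)$ we may take $z=y-\ell e$ with any unit vector $e$. Thus $|\nabla\ln u|\le(N-2)/(2\ell)$ on $\overline B_\ell(x_0)$, and
$$u\ge\beta M\quad\text{on }\overline B_\ell(x_0),\qquad \beta=\exp\Big(-\frac{N-2}2\Big). \tag{4.6}$$

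Put $b=\beta M\ell^{N-2}=\frac12\beta c_1R^{N-2}m$. Since $u$ is superharmonic, (4.3) and (4.6) give
$$u(y)\ge b\,|y-x_0|^{2-N}\qquad\text{for }\ell\le|y-x_0|\le R. \tag{4.7}$$

### Step 4: dimensions $N\ge4$

Insert (4.7) into (4.5), using that $P$ is nonnegative and nondecreasing. The substitution $s=b|y-x_0|^{2-N}$ gives
$$b^{\frac N{N-2}}\int_{bR^{2-N}}^{\beta M}P(s)\,s^{-1-\frac N{N-2}}\,ds\le Cm^2.$$
Recall that $b$ is a fixed multiple of $m$, and that $m\le C$. Choose $s_0\ge1$, independent of $u$, with $bR^{2-N}\le s_0$. For $N\ge4$ we have $N/(N-2)\le2$. So either $\beta M\le s_0$, or
$$\int_{s_0}^{\beta M}\frac{P(s)}{s^3}\,ds\le Cm^{\frac{N-4}{N-2}}\le C. \tag{4.8}$$

It remains to show that $\int^\infty P(s)s^{-3}\,ds=\infty$. We have
$$\Big(\frac{F(s)}{s^{p+1}}\Big)'=-\frac{P(s)}{(N-2)s^{p+2}},$$
and $F(s)/s^{p+1}\to0$ by (S). Therefore
$$\frac{F(s)}{s^2}=\frac{s^{p-1}}{N-2}\int_s^\infty\frac{P(t)}{t^{p+2}}\,dt\le\frac1{N-2}\int_s^\infty\frac{P(t)}{t^3}\,dt.$$
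If the last integral were finite, then $F(s)/s^2\to0$, contrary to (S). Hence (4.8) bounds $M$, which proves (a).

### Step 5: dimension $N=3$

Now $m$ is a fixed multiple of $M\ell$. By (4.5) and (4.6),
$$P(\beta M)\,\ell^3\le CM^2\ell^2. \tag{4.9}$$
We need a lower bound for $\ell$. Put
$$f^*=\max_{[0,M]}f,\qquad \delta=\min\{R,(M/f^*)^{1/2}\},$$
and let $\bar u(t)$ be the mean of $u$ over $\partial B_t(x_0)$.

The function $u+f^*|y-x_0|^2/6$ is subharmonic, so $\bar u(\delta)\ge M/2$. The function $t\bar u(t)$ is concave and nonnegative on $[0,4R]$. Hence $t\bar u(t)\ge\delta M/4$ for $R\le t\le2R$. Integrating gives $m\ge c\delta M$, that is, $\ell\ge c\delta$.

Now (4.9) yields
$$\frac{P(\beta M)}{M^4}\le\frac C{M^2\delta}\le C\max\Big\{M^{-2},\ \Big(\frac{f^*}{M^5}\Big)^{1/2}\Big\}.$$
By (S), the right side tends to zero as $M\to\infty$. Under the hypothesis of (b), $M$ is therefore bounded.

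Finally, $f_\alpha$ satisfies (S) and (M) for every $\alpha>0$. When $N=3$, formula (4.1) gives, for large $s$,
$$P(s)\ge cs^6\big(L(s/2)-L(s)\big)\ge cs^6(\ln s)^{-\alpha-1}.$$
So (b) applies to $f_\alpha$, and Theorem 1 is proved. ∎

## References

The two-power equation that approximates the example of Theorem 2 at each height was studied by Merle and Peletier [16]. For the role of the Robin function in slightly subcritical power problems, see Han [13].

1. M. Ben Ayed, H. Fourti, R. Ghoudi, *Multispike solutions for a slightly subcritical elliptic problem with non-power nonlinearity*, arXiv:2204.00589.
2. H. Berestycki, L. Nirenberg, *On the method of moving planes and the sliding method*, Bol. Soc. Brasil. Mat. 22 (1991), 1–37.
3. G. Bianchi, H. Egnell, *A note on the Sobolev inequality*, J. Funct. Anal. 100 (1991), 18–24.
4. H. Brezis, R. E. L. Turner, *On a class of superlinear elliptic problems*, Comm. Partial Differential Equations 2 (1977), 601–614.
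5. A. Castro, R. Pardo, *A priori bounds for positive solutions of subcritical elliptic equations*, preprint (2013), arXiv:1303.0648.
6. A. Castro, R. Pardo, *A priori bounds for positive solutions of subcritical elliptic equations*, Rev. Mat. Complut. 28 (2015), 715–731.
7. A. Castro, R. Pardo, *A priori estimates for positive solutions to subcritical elliptic problems in a class of non-convex regions*, Discrete Contin. Dyn. Syst. Ser. B 22 (2017), 783–790.
8. M. Clapp, R. Pardo, A. Pistoia, A. Saldaña, *A solution to a slightly subcritical elliptic problem with non-power nonlinearity*, J. Differential Equations 275 (2021), 418–446.
9. D. G. de Figueiredo, P.-L. Lions, R. D. Nussbaum, *A priori estimates and existence of positive solutions of semilinear elliptic equations*, J. Math. Pures Appl. 61 (1982), 41–63.
10. S. Deng, F. Yu, *Sign changing bubble tower solutions to a slightly subcritical elliptic problem with non-power nonlinearity*, arXiv:2306.02973.
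11. J. García-Melián, L. Iturriaga, H. Ramos Quoirin, *A priori bounds and existence of solutions for slightly superlinear elliptic problems*, Adv. Nonlinear Stud. 15 (2015), 923–938.
12. B. Gidas, J. Spruck, *A priori bounds for positive solutions of nonlinear elliptic equations*, Comm. Partial Differential Equations 6 (1981), 883–901.
13. Z.-C. Han, *Asymptotic approach to singular solutions for nonlinear elliptic equations involving critical Sobolev exponent*, Ann. Inst. H. Poincaré Anal. Non Linéaire 8 (1991), 159–174.
14. A. Li, Y. Y. Li, *On some conformally invariant fully nonlinear equations, II. Liouville, Harnack and Yamabe*, Acta Math. 195 (2005), 117–154.
15. Y. Y. Li, L. Zhang, *Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations*, J. Anal. Math. 90 (2003), 27–87.
16. F. Merle, L. A. Peletier, *Asymptotic behaviour of positive solutions of elliptic equations with critical and supercritical growth, II. The nonradial case*, J. Funct. Anal. 105 (1992), 1–41.
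17. R. Pardo, *On the existence of a priori bounds for positive solutions of elliptic problems, I*, Rev. Integr. Temas Mat. 37 (2019), 77–111.
18. P. Quittner, P. Souplet, *Liouville theorems and universal estimates for superlinear elliptic problems without scale invariance*, arXiv:2407.04154.
19. O. Rey, *The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent*, J. Funct. Anal. 89 (1990), 1–52.
20. P. Souplet, *Universal estimates and Liouville theorems for superlinear problems without scale invariance*, Discrete Contin. Dyn. Syst. 43 (2023), 1702–1734.
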